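\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Mean value estimates for homogeneous Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp bounds for all moments of the Weyl sum attached to the general form of degree $k$ in $d\ge2$ variables. We deduce the asymptotic formula for linear spaces on diagonal hypersurfaces in an essentially optimal number of variables, and the growth rate predicted by Manin's conjecture for lines, in more than $k(k+1)$ variables.
\end{abstract}
\maketitle

\section{Introduction}

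Fix integers $d,k\ge2$. Let $r_j=\binom{k+j-1}{k}$ be the number of monomials of degree $k$ in $j$ variables, put $r=r_d$, and let
$$\nu:\R^d\to\R^r,\qquad \nu(x)=(x_1^{i_1}\cdots x_d^{i_d})_{i_1+\dots+i_d=k}$$
be the Veronese map. With $e(z)=e^{2\pi iz}$, consider the Weyl sum
$$f_N(\alpha)=\sum_{x\in\Z^d\cap[-N,N]^d}e(\alpha\cdot\nu(x)).$$
Its phase is the general form of degree $k$, with no terms of lower degree. For binary cubics, for example,
$$f_N(\alpha)=\sum_{|x_1|,|x_2|\le N}e(\alpha_1x_1^3+\alpha_2x_1^2x_2+\alpha_3x_1x_2^2+\alpha_4x_2^3).$$

For $p\ge2$ define
$$E(p)=\max\Big\{\frac{dp}2,\ \max_{2\le j\le d}(jp-kr_j)\Big\}.$$
It is easy to see that
\begin{equation}\label{lower}
\int_{[0,1]^r}|f_N|^p\gtrsim N^{E(p)}.
\end{equation}
Indeed, the first exponent comes from Parseval's identity. For the others, average $f_N$ over the coefficients of all monomials that involve one of $x_{j+1},\dots,x_d$. What remains is the corresponding sum in $j$ variables, which has size $\sim N^j$ on a box of measure $\sim N^{-kr_j}$.

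We prove that \eqref{lower} is essentially an equality.

\begin{theorem}\label{main}
Let $d,k\ge2$ and let $a_x$ be complex numbers with $|a_x|\le1$.
\begin{enumerate}
\item For each $p\ge2$ and $N\ge1$,
$$\int_{[0,1]^r}\Big|\sum_{x\in\Z^d\cap[-N,N]^d}a_xe(\alpha\cdot\nu(x))\Big|^pd\alpha\lesssim_\epsilon N^{E(p)+\epsilon}.$$
\item If $d=2$, $p=k(k+1)$ and $1\le Y\le Z$, then
$$\int_{[0,1]^{r}}\Big|\sum_{1\le|x_1|\le Y,\ |x_2|\le Z}a_xe(\alpha\cdot\nu(x))\Big|^pd\alpha\lesssim_\epsilon Z^\epsilon(YZ)^{p/2}.$$
\end{enumerate}
\end{theorem}

Implicit constants may always depend on $d,k,p$. Since $r_j$ is convex in $j$, we have $E(p)=dp-kr$ precisely when $p$ is at least
$$p_c=\max\Big\{\frac{2kr}d,\ k(r-r_{d-1})\Big\}=\max\Big\{2\binom{k+d-1}{d},\ k\binom{k+d-2}{d-1}\Big\}.$$
In particular $p_c=k(k+1)$ when $d=2$.

The analogous bound for $d=1$, namely $N^{\epsilon}(N^{p/2}+N^{p-k})$, is Hypothesis K$^*$ in Waring's problem \cite{Ho}. It is open for every $k\ge3$, and we have nothing to say about it. Theorem \ref{main} shows that the hypothesis becomes provable in every higher dimension.

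\medskip

The even moments of $f_N$ count solutions of a system that is not translation invariant. It governs the rational linear spaces on diagonal hypersurfaces, and this application led Parsell \cite{Pa1,Pa3,Pa4} to restore invariance by adjoining all equations of lower degree. Parsell, Prendiville and Wooley \cite{PPW} obtained near-optimal bounds for the enlarged systems. Bourgain and Demeter \cite{BD} brought decoupling to the problem, settling the quadratic system in two dimensions and part of the cubic one. After \cite{BDG} and \cite{BDGuo}, Guo and Zhang \cite{GZ} proved the sharp bound for all these Parsell--Vinogradov systems.

The added equations are expensive. For fixed $d$ they yield the exponent $dp-kr$ only once $p$ has order $k^{d+1}$, whereas $p_c$ has order $k^d$. For $d=2$ they require $p\ge k(k+1)(k+2)/3$. The strongest earlier results we know of are those of Yeon \cite{Ye} and Parsell and Yeon \cite{PY}, who obtain the asymptotic formula for lines on diagonal cubic hypersurfaces in $19$ and then $18$ variables. Theorem \ref{main} gives $13$, and more generally $p_c+1$ for all $d$ and $k$. We explain in Section \ref{sec:nt} why this is essentially best possible.

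There are several related results. Parsell \cite{Pa2} used smooth numbers to get a lower bound for the number of lines, with a number of variables of order $k^2\log k$. If one point of the line is fixed, the equations become a one dimensional Vinogradov system, which Wooley \cite{Wo1} exploited to find lines with $k(k+1)$ variables. Brandes \cite{Br1,Br2} treats general hypersurfaces in exponentially many variables. Sharp estimates for some other systems lacking translation invariance appear in \cite{Wo2}. For $k=2$ our range $p>2d+2$ is the one familiar from Siegel's mass formula, so the main interest lies in $k\ge3$.

\medskip

We will use the theorem of Guo and Zhang in dimension $d-1$ rather than $d$, and replace the missing translations by the action of $\GL_d(\R)$. The frequencies $\nu(x)$ lie on a cone over the Parsell--Vinogradov manifold of dimension $d-1$. There are about $N^d$ rational directions of height $N$, with mean spacing $N^{-d/(d-1)}$. Decoupling down to this scale would produce exactly the exponent $dp-kr$ for large $p$, if the directions were evenly spread.

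When $d=2$ they are $N^{-2}$ separated, and the theorem follows quickly from \cite{BDG} and the treatment of cones by Pramanik and Seeger \cite{PS}. We have not found even this case in the literature. When $d\ge3$ the directions accumulate on rational subspaces at many scales, and these subspaces are responsible for the intermediate terms in $E(p)$.

To deal with them we rescale each cap to unit size, which turns $\Z^d$ into another lattice. The successive minima of that lattice decide in which dimension to decouple next. The key fact, proved in Section \ref{sec:main}, is that decoupling along a $j$-dimensional subspace is paid for by a decrease, at rate $1-1/j$, of one fixed height function on the space of lattices. Following successive minima along such trajectories is an idea from homogeneous dynamics and the parametric geometry of numbers, see \cite{EMM,DFSU}. The hierarchy of scales that we use is borrowed from Bourgain and Guth \cite{BG}.

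\section{Diophantine consequences}\label{sec:nt}

We give two applications of Theorem \ref{main}. Fix nonzero integers $c_1,\dots,c_s$, on which implicit constants in this section may depend. For a matrix $U\in\R^{s\times d}$ with rows $u_1,\dots,u_s$, put
$$P(U)=c_1\nu(u_1)+\dots+c_s\nu(u_s).$$
The equation $P(U)=0$ says that the column span of $U$ lies on the hypersurface
\begin{equation}\label{hyp}
c_1w_1^k+\dots+c_sw_s^k=0.
\end{equation}
The equation $P(U)=n$ is Waring's problem for forms: it asks to write a given form as a combination of $k$th powers of linear forms. A solution is \emph{nonsingular} if the derivative of $P$ has rank $r$ there.

\subsection{Linear spaces on diagonal hypersurfaces}
Let $\B=\B_1\times\dots\times\B_s$, where each $\B_i\subset\R^d$ is a product of bounded intervals. Define
$$S_i(a/q)=\frac1{q^{d}}\sum_{x\bmod q}e\Big(\frac{c_ia\cdot\nu(x)}q\Big),\qquad v_i(\gamma)=\int_{\B_i}e(c_i\gamma\cdot\nu(x))\,dx,$$
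$$\mathfrak S(n)=\sum_{q\ge1}\sum_{a}e\Big(-\frac{a\cdot n}q\Big)\prod_{i=1}^sS_i(a/q),\qquad \mathfrak J_\B(m)=\int_{\R^r}e(-\gamma\cdot m)\prod_{i=1}^sv_i(\gamma)\,d\gamma .$$
Sums over $a$ run over $a\in(\Z/q\Z)^r$ with $\gcd(a,q)=1$.

\begin{theorem}\label{asym}
Let $s>p_c$. Then $\mathfrak S$ and $\mathfrak J_\B$ converge absolutely, and there is $\delta>0$ such that the number of integer matrices $U\in N\B$ with $P(U)=n$ is
$$\mathfrak S(n)\,\mathfrak J_\B(N^{-k}n)\,N^{ds-kr}+O(N^{ds-kr-\delta}),$$
uniformly in $N\ge1$, $n\in\Z^r$ and $\B_i\subset[-1,1]^d$.

Moreover, $\mathfrak S(n)>0$ if $P(U)=n$ has a nonsingular solution over $\Z_\ell$ for every prime $\ell$, and $\mathfrak J_\B(m)>0$ if $P(U)=m$ has a nonsingular solution in the interior of $\B$.
\end{theorem}

The theorem fails for every even $s<p_c$. Indeed, with $c_i=(-1)^i$ and $n=0$ the count in $[-N,N]^{s\times d}$ is $\int|f_N|^s$, and $E(s)>ds-kr$ in \eqref{lower}. When $(d-2)(k-2)\ge2$ the obstruction does not depend on special coefficients. Then $p_c=k(r-r_{d-1})$, and for $s$ strictly between the critical exponents of dimensions $d-1$ and $d$ the solutions with vanishing last column are already too numerous, provided their system has nonsingular local solutions.

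Put $F_i(\alpha)=\sum_{x\in\Z^d\cap N\B_i}e(c_i\alpha\cdot\nu(x))$. Using the maximum norm, let $\mathfrak M(Q)\subset(\R/\Z)^r$ consist of the points $a/q+N^{-k}\gamma$ with $q\le Q$ and $|\gamma|\le Q$. A weak Weyl inequality will be enough.

\begin{lemma}\label{weyl}
There is $\sigma>0$ such that $|F_i(\alpha)|\lesssim N^dQ^{-\sigma}$ whenever $Q\ge1$ and $\alpha\notin\mathfrak M(Q)$.
\end{lemma}

\begin{proof}
We recall the one variable statement \cite[Proposition 4.3]{GT}. Let $\phi$ be a real polynomial of degree at most $k$, and let $\beta$ be its coefficient of $t^k$. If $|\sum_{t\le L}e(\phi(t))|\ge\tau L$ with $0<\tau<\frac12$, then $\dist(q\beta,\Z)\lesssim\tau^{-C}L^{-k}$ for some $1\le q\lesssim\tau^{-C}$, where $C=C(k)$.

Suppose $|F_i(\alpha)|\ge\tau N^d$ with $0<\tau<\frac12$. For nonzero $h\in\{0,\dots,k\}^d$, the set $\Z^d\cap N\B_i$ splits into $O(N^{d-1})$ progressions with difference $h$, each of length $O(N)$. On one of them the sum has size $\gtrsim\tau N$, so its length is also $\gtrsim\tau N$. The coefficient of $t^k$ along it is $c_i\alpha\cdot\nu(h)$. Hence, after increasing $C$, there is $q_h\lesssim\tau^{-C}$ with $\dist(q_h\alpha\cdot\nu(h),\Z)\lesssim\tau^{-C}N^{-k}$.

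By interpolation, each coordinate of $\alpha$ is a fixed rational linear combination of the numbers $\alpha\cdot\nu(h)$. Therefore $\alpha\in\mathfrak M(C'\tau^{-C'})$ for some constant $C'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Splitting into residue classes gives the usual approximation
\begin{equation}\label{approx}
F_i(a/q+N^{-k}\gamma)=N^dS_i(a/q)v_i(\gamma)+O(N^{d-1}Q^2),\qquad q,|\gamma|\le Q\le N.
\end{equation}
The set $\mathfrak M(Q)$ has measure $O(Q^{2r+1}N^{-kr})$, and its arcs are disjoint if $2Q^3<N^k$.

We first treat the series and the integral. Take $N=Q^{2r+3}$ and integrate $|F_i|^{p_c}$ over $\mathfrak M(Q)$. By \eqref{approx} and Theorem \ref{main},
$$\Big(\sum_{q\le Q}\sum_a|S_i(a/q)|^{p_c}\Big)\int_{|\gamma|\le Q}|v_i(\gamma)|^{p_c}d\gamma\lesssim_\epsilon Q^\epsilon .$$
The first factor is at least $1$, and the second is $\gtrsim1$ when $\B_i=[-1,1]^d$. So each factor is $O_\epsilon(Q^\epsilon)$, uniformly in $\B_i$.

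Next fix $a/q$ and $\gamma$, and let $N\to\infty$. For large $N$ the point $a/q+N^{-k}\gamma$ is outside $\mathfrak M(\frac12\max(q,|\gamma|))$. Thus Lemma \ref{weyl} and \eqref{approx} give $|S_i(a/q)|\lesssim q^{-\sigma}$ and $|v_i(\gamma)|\lesssim(1+|\gamma|)^{-\sigma}$. By H\"older's inequality and dyadic summation, the contributions of $q>Q$ to $\mathfrak S$ and of $|\gamma|>Q$ to $\mathfrak J_\B$ are $O_\epsilon(Q^{\epsilon-\sigma(s-p_c)})$, even with absolute values inside.

The number of solutions is the integral of $e(-\alpha\cdot n)\prod F_i(\alpha)$ over $[0,1]^r$. Let $Q=N^{1/(4r+6)}$. By Lemma \ref{weyl}, H\"older's inequality and Theorem \ref{main}, the complement of $\mathfrak M(Q)$ contributes
$$\lesssim_\epsilon(N^dQ^{-\sigma})^{s-p_c}N^{dp_c-kr+\epsilon}.$$
By \eqref{approx}, the set $\mathfrak M(Q)$ contributes $N^{ds-kr}$ times the product of the truncated series and integral, with error $O(N^{ds-kr-1/2})$. This proves the asymptotic formula.

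The function $\mathfrak J_\B$ is the continuous density of the image under $P$ of Lebesgue measure on $\B$. It is therefore positive at the image of a nonsingular interior point. The series $\mathfrak S(n)$ is the absolutely convergent product of the $\ell$-adic densities, and by Hensel's lemma each density is positive in the presence of a nonsingular solution.
\end{proof}

For $g\in\GL_d(\R)$ let $gU$ be the matrix with rows $gu_i$, and put $A=s-kr/d$. The next lemma shows in particular that the solutions of $P(U)=0$ whose columns fail to span a $d$-dimensional space are negligible.

\begin{lemma}\label{measure}
Let $s>p_c$. There is a Radon measure $\mu$ on $\R^{s\times d}$ such that, for continuous compactly supported $w$,
$$\lim_{N\to\infty}N^{-dA}\sum_{U\in\Z^{s\times d},\ P(U)=0}w(U/N)=\mathfrak S(0)\int w\,d\mu .$$
It satisfies $\mu(gV)=|\det g|^A\mu(V)$ for Borel sets $V$, and it gives no mass to the matrices of rank less than $d$. It is nonzero if $P(U)=0$ has a nonsingular real solution.
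\end{lemma}

\begin{proof}
Let $\chi$ be a continuous compactly supported probability density on $\R^r$, and put $d\mu_t=t^{-r}\chi(P(U)/t)\,dU$. Since $\mathfrak J_\B$ is continuous, $\mu_t(\B)\to\mathfrak J_\B(0)$ as $t\to0$, for every box $\B$. Approximating $w$ by step functions, we see that $\mu_t$ converges vaguely to a measure $\mu$ independent of $\chi$, and that Theorem \ref{asym} gives the stated limit. The last assertion follows from the positivity of $\mathfrak J_\B(0)$.

We have $\nu(gx)=\rho(g)\nu(x)$ for a matrix $\rho(g)$ with $|\det\rho(g)|=|\det g|^{kr/d}$. A change of variables, together with the independence of $\chi$, gives the transformation law.

Finally, a bounded set of matrices of rank less than $d$ is covered by $O(t^{1-d})$ images of a fixed ball under maps $g$ of determinant $t$. Its measure is thus $O(t^{A+1-d})$, and $A>kr/d\ge d+1$.
\end{proof}

\subsection{Lines of bounded height}
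Now let $d=2$, so that $A=s-k(k+1)/2$. A rational line in $\mathbb P^{s-1}$ corresponds to a primitive lattice of rank two in $\Z^s$, and its height is the covolume of that lattice. Call a line, or a lattice of rank two, \emph{general} if none of its Pl\"ucker coordinates vanishes.

\begin{theorem}\label{manin}
Let $s>k(k+1)$. The number of general rational lines of height at most $B$ on the hypersurface \eqref{hyp} is $(C+o(1))B^{s-k(k+1)/2}$. The constant $C$ is positive if $P(U)=0$ has nonsingular solutions over $\R$ and over every $\Z_\ell$.
\end{theorem}

This is the exponent that Manin's conjecture \cite{FMT} predicts for the variety of lines. We do not attempt to identify $C$ with Peyre's constant.

\begin{proof}
Let $L(B)$ count the general lattices, primitive or not, that lie on \eqref{hyp} and have covolume at most $B$. Each has a reduced basis $y,z\in\Z^s$, meaning that $|y|\le|z|$ and $2|y\cdot z|\le|y|^2$ in the Euclidean norm. There are $O(1)$ such bases, and exactly four if both inequalities are strict. Also $|y||z|\sim|y\wedge z|$.

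Let $\mathcal R_T$ be the compact set of real reduced pairs with $T^{-1}\le|y\wedge z|\le1$ and $|z|\le T|y|$. Let $V$ be the set of rank two matrices for which equality holds in one of the inequalities defining $\mathcal R_T$. For each $U$, the set of $g\in\GL_2(\R)$ with $gU\in V$ has Haar measure zero. Fubini's theorem and the transformation law of $\mu$ give $\mu(V)=0$.

Solutions in $[-N,N]^{s\times2}$ with a vanishing Pl\"ucker coordinate are negligible. Indeed, $y_1z_2=y_2z_1$ has $O_\epsilon(N^{2+\epsilon})$ solutions, so their number is
$$\lesssim_\epsilon N^{2+\epsilon}\|f_N\|_s^{s-2}\lesssim_\epsilon N^{2A+2-4A/s+\epsilon s},$$
and $2A>s$. By Lemma \ref{measure}, the lattices counted by $L(B)$ with a basis in $B^{1/2}\mathcal R_T$ therefore number $(\frac14\mathfrak S(0)\mu(\mathcal R_T)+o(1))B^A$.

To control the other lattices, we claim that for $1\le Y\le Z$ there are
\begin{equation}\label{cusp}
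\lesssim(YZ)^A(Y/Z)^{1/2}
\end{equation}
general lattices on \eqref{hyp} whose reduced basis has $Y\le|y|<2Y$ and $Z\le|z|<2Z$. Each of them supplies at least $Z/Y$ solutions $(y,z+my)$, with $|m|\le Z/Y$. These lie in the box $([-2Y,2Y]\times[-4Z,4Z])^s$, and at most one $y_i$ vanishes. It suffices to show that there are $O((YZ)^A(Z/Y)^{1/2})$ such solutions.

Suppose first that $(Z/Y)^A\le Z^\delta$, and apply Theorem \ref{asym} with $N=4Z$. By scaling, $\mathfrak J_\B(0)\lesssim(Y/Z)^A$, so both terms there are $O((YZ)^A)$. Suppose instead that $(Z/Y)^A>Z^\delta$. Estimate trivially the sum over one row, chosen to contain the vanishing $y_i$ if there is one. Apply H\"older's inequality and Theorem \ref{main}(2) to the other $s-1\ge k(k+1)$ rows. This gives $O_\epsilon(Z^\epsilon(YZ)^A)$, which is enough with $\epsilon=\delta/(2A)$. The claim follows.

Summing \eqref{cusp} dyadically, we find that $L(B)\lesssim B^A$, and that the lattices with no basis in $B^{1/2}\mathcal R_T$ number $O(T^{-1/2}B^A)$. Hence
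$$\lim_{B\to\infty}B^{-A}L(B)=\tfrac14\mathfrak S(0)\sup_T\mu(\mathcal R_T).$$
Countably many images of the sets $\mathcal R_T$ under $\GL_2(\R)$ cover the matrices of rank two. So the limit is positive under the stated local conditions.

Finally, a lattice of rank two has $\sum_{m\mid n}m$ sublattices of index $n$. Since $A>2$, M\"obius inversion shows that restricting to primitive lattices divides the limit by $\zeta(A)\zeta(A-1)$.
\end{proof}

\section{A decoupling inequality}\label{sec:dec}

From now on $p\ge2$ is fixed. Put $J(0)=0$ and, for $n\ge1$,
$$J(n)=\max\Big\{\frac{np}2,\ \max_{1\le m\le n}(mp+n-m-\mathcal K_m)\Big\},\qquad \mathcal K_m=\frac{m}{m+1}\,kr_{m+1}.$$
Let $\Phi_n(t)$ be the vector of all monomials in $t\in\R^n$ of degrees $1,\dots,k$. The letter $K\ge2$ will denote a power of two, and a \emph{$K$-cube} is a closed dyadic subcube of the unit cube with side $1/K$.

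The following is the theorem of Guo and Zhang \cite{GZ}, in the formulation of \cite[Theorem 1.1]{GZK}. The case $n=1$ is due to \cite{BDG}, and the case $n=k=2$ to \cite{BD}.

\begin{theorem}\label{GZ}
There is $c_0=c_0(n,k)>0$ with the following property. Suppose that for each $K$-cube $\omega\subset[0,1]^n$ the function $G_\omega$ has Fourier support within distance $c_0K^{-k}$ of $\Phi_n(\omega)$. Then
$$\Big\|\sum_\omega G_\omega\Big\|_{L^p}^p\lesssim_\epsilon K^{J(n)-n+\epsilon}\sum_\omega\|G_\omega\|_{L^p}^p.$$
\end{theorem}

We need a version for exponential sums with frequencies on a cone. If $f$ is a trigonometric polynomial on $\R^r$ with arbitrary real frequencies, then $|f|^p$ is almost periodic. Its mean value, denoted $\|f\|_p^p$, satisfies
\begin{equation}\label{mean}
\lim_{T\to\infty}T^{-r}\int_{\R^r}|f(\alpha)|^pw(\alpha/T)\,d\alpha=\|f\|_p^p\int w,\qquad w\in L^1(\R^r).
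\end{equation}
For integer frequencies, $\|f\|_p$ is the norm in $L^p([0,1]^r)$. Given a finite set $X\subset\R^d$, let
$$W(X)=\sup_{|a_x|\le1}\Big\|\sum_{x\in X}a_xe(\alpha\cdot\nu(x))\Big\|_p.$$
This quantity is monotone, subadditive and at most $|X|$. Since $\nu(gx)=\rho(g)\nu(x)$, it follows from \eqref{mean} that
\begin{equation}\label{inv}
W(gX)=W(X),\qquad g\in\GL_d(\R).
\end{equation}

For a parameter $0<\kappa\le1$ and a cube $\theta\subset[0,1]^{d-1}$, define the sector
$$\Omega_\theta=\{y(t,1):\ t\in\theta,\ 1\le y\le1+\kappa\},\qquad\Omega=\Omega_{[0,1]^{d-1}}.$$
We call $t$ the \emph{slope} and $(t,1)$ the \emph{direction} of the point $y(t,1)$.

\begin{proposition}\label{step}
There is $c_1=c_1(d,k)>0$ such that the following holds if $\kappa\le c_1K^{-k}$. Let $H\subset\R^d$ be a subspace of dimension $j\ge1$. Let $X\subset\Omega$ be a finite set, all of whose directions are within $1/K$ of $H$. Then
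$$W(X)^p\lesssim_\epsilon K^{J(j-1)+\epsilon}\max_\theta W(X\cap\Omega_\theta)^p,$$
where $\theta$ runs over the $K$-cubes in $[0,1]^{d-1}$. The implicit constant does not depend on $H$, $K$ or $\kappa$.
\end{proposition}

\begin{proof}
We may assume that $X$ is nonempty. If $h\in H$ is within $1/K$ of a direction $(t,1)$, then $h_d\ge\frac12$ and $h/h_d$ is within $O(1/K)$ of $(t,1)$. So all slopes of $X$ are within $O(1/K)$ of the affine plane $\Pi=\{t:(t,1)\in H\}$, which has dimension $n=j-1$. If $n=0$ they lie in $O(1)$ cubes $\theta$, and we are done.

Let $n\ge1$. The projection onto some $n$ of the coordinates is bi-Lipschitz on $\Pi$, with a constant depending only on $d$. Say this projection is $t\mapsto t'=(t_1,\dots,t_n)$. Partition $X$ into sets $X_\omega$ according to a $K$-cube $\omega\subset[0,1]^n$ containing $t'$. Each $X_\omega$ is covered by $O(1)$ sectors $\Omega_\theta$.

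For $x=y(t,1)$, consider the coordinates of $\nu(x)$ that involve only $x_1,\dots,x_n,x_d$, other than $x_d^k$. They form the vector $y^k\Phi_n(t')$, which is within $\frac12c_0K^{-k}$ of $\Phi_n(t')$ if $c_1$ is small enough.

Let $f_\omega$ be any exponential sum with frequencies in $\nu(X_\omega)$, and let $\phi\ne0$ be a Schwartz function on $\R^r$ with compactly supported Fourier transform. For large $T$ we may apply Theorem \ref{GZ} to $f_\omega(\alpha)\phi(\alpha/T)$, as a function of the variables dual to the chosen coordinates. Integrate in the remaining variables and let $T\to\infty$. By \eqref{mean},
$$\Big\|\sum_\omega f_\omega\Big\|_p^p\lesssim_\epsilon K^{J(n)-n+\epsilon}\sum_\omega\|f_\omega\|_p^p.$$
There are $K^n$ cubes $\omega$, so the result follows.
\end{proof}

\section{Successive minima}

Let $\Lambda\subset\R^d$ be a lattice of full rank, with Euclidean successive minima $\lambda_1\le\dots\le\lambda_d$. For a parameter $b>0$ define its height by
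$$\Psi(\Lambda)=\Big(\sum_{i=1}^d\lambda_i^{-b}\Big)^{1/b}.$$
Thus $\lambda_1^{-1}\le\Psi(\Lambda)\le d^{1/b}\lambda_1^{-1}$. We will take $b$ very small. This smooths the maximum, and allows $\Psi$ to register a gain when only some of several equal minima increase.

A \emph{flag} in $\Lambda$ is a chain of primitive sublattices $0=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_d=\Lambda$, with $\Lambda_i$ of rank $i$. If $D_i$ is the covolume of $\Lambda_i$ and $D_0=1$, we call $l_i=D_i/D_{i-1}$ the \emph{lengths} of the flag. They need not be increasing.

Choose independent vectors realizing the successive minima, and let $H_i$ be the span of the first $i$ of them. The lattice $\Lambda\cap H_i$ has successive minima $\lambda_1,\dots,\lambda_i$. By Minkowski's second theorem, the flag $(\Lambda\cap H_i)_i$ has lengths
\begin{equation}\label{mink}
l_i\sim\lambda_i,
\end{equation}
with constants depending only on $d$. An arbitrary flag still gives an upper bound for the height.

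\begin{lemma}\label{flag}
If some flag in $\Lambda$ has lengths $l_1,\dots,l_d$, then $\Psi(\Lambda)^b\le\sum_il_i^{-b}$.
\end{lemma}

\begin{proof}
Take a basis $u_1,\dots,u_d$ of $\Lambda$ adapted to the flag, with Gram--Schmidt orthonormalization $e_1,\dots,e_d$. Then $u_i-l_ie_i$ lies in the span of $e_1,\dots,e_{i-1}$.

Let $w$ be the wedge product of vectors realizing $\lambda_1,\dots,\lambda_m$. It is a nonzero integer combination $\sum n_Iu_I$ of the basic wedge products, where $|I|=m$. Among the $I$ with $n_I\ne0$, pick one maximizing $\sum_{i\in I}i$. The coefficient of $e_I$ in $w$ is then $n_I\prod_{i\in I}l_i$. By Hadamard's inequality,
$$\lambda_1\cdots\lambda_m\ge|w|\ge\min_{|I|=m}\prod_{i\in I}l_i .$$

Let $\xi_i=-\log\lambda_i$, and let $\zeta_1\ge\dots\ge\zeta_d$ be the numbers $-\log l_i$ in decreasing order. We have shown that all partial sums of $\zeta_i-\xi_i$ are nonnegative. By convexity,
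$$\sum_i(e^{b\zeta_i}-e^{b\xi_i})\ge b\sum_ie^{b\xi_i}(\zeta_i-\xi_i).$$
The right side is nonnegative by partial summation, because $e^{b\xi_i}$ is nonincreasing.
\end{proof}

\begin{lemma}\label{soft}
Let $0<\eta<1$, $b\log K\le\eta$ and $1\le j\le d$. Then
$$\Big(\lambda_j^{-b}+\sum_{i\ne j}(K\lambda_i)^{-b}\Big)^{1/b}\le K^{-(1-\frac1j)+\frac\eta2}\,\Psi(\Lambda).$$
\end{lemma}

\begin{proof}
Put $x=b\log K$ and $\tau=\lambda_j^{-b}\Psi(\Lambda)^{-b}$. The ordering of the minima gives $\tau\le1/j$. The expression in parentheses is $\Psi(\Lambda)^b$ times
$$1-(1-\tau)(1-e^{-x})\le1-\Big(1-\frac1j\Big)x+\frac{x^2}2\le\exp\Big(-\Big(1-\frac1j\Big)x+\frac{\eta x}2\Big).$$
Now raise to the power $1/b$.
\end{proof}

\section{Rescaling}

Let $\theta=c+[0,1/K]^{d-1}$ be a $K$-cube, and define
$$g_\theta(u,y)=(K(u-cy),\,y),\qquad(u,y)\in\R^{d-1}\times\R.$$
This map sends $\Omega_\theta$ onto $\Omega$. It does not change the last coordinate, so the thickness $\kappa$ is preserved. If we put
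$$M(\Lambda)=W(\Lambda\cap\Omega)^p,$$
then \eqref{inv} gives
\begin{equation}\label{resc}
W(\Lambda\cap\Omega_\theta)^p=M(g_\theta\Lambda).
\end{equation}
A composition of such maps is again of the form $g_\Theta$, where the side of $\Theta$ is the product of the sides.

The effect of $g_\theta$ on a subspace depends on how close the subspace comes to the sector.

\begin{lemma}\label{vol}
Let $t\in\theta$ and $v=(t,1)$, and let $H$ be a subspace of dimension $i\ge1$. Then $g_\theta$ multiplies $i$-dimensional volumes in $H$ by a factor comparable to
$$K^{i-1}\max\{1,K\dist(v,H)\},$$
with constants depending only on $d$.
\end{lemma}

\begin{proof}
Let $S$ be the linear map that fixes $v$ and multiplies $v^\perp$ by $K$. Since $|g_\theta v|\lesssim1$ and $\|g_\theta\|\lesssim K$, the map $g_\theta S^{-1}$ has bounded norm. It has determinant $1$, so its inverse is bounded too. We may therefore replace $g_\theta$ by $S$.

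Choose an orthonormal basis of $H$ with $i-1$ vectors in $v^\perp$. The last vector makes with $\R v$ the same angle $\varphi$ as $H$ does. The images of these vectors under $S$ are still orthogonal, so the factor is $K^{i-1}(\cos^2\varphi+K^2\sin^2\varphi)^{1/2}$. It remains to note that $\sin\varphi\sim\dist(v,H)$.
\end{proof}

\section{The main inequality}\label{sec:main}

Fix $0<\eta<1$. Choose powers of two
$$1=K_0<K_1<\dots<K_d,$$
where each $K_j$ with $j\ge1$ is sufficiently large in terms of $d,k,p,\eta$ and $K_{j-1}$. Then set
$$\kappa=c_1K_d^{-k},\qquad b=\frac{\eta}{\log K_d}.$$
None of these parameters depends on $N$.

\begin{proposition}\label{key}
For each lattice $\Lambda$ with $M(\Lambda)>0$ there are $j\in\{1,\dots,d\}$ and a $K_j$-cube $\theta$ such that
\begin{equation}\label{cost}
M(\Lambda)\le K_j^{J(j-1)+\eta}\,M(g_\theta\Lambda)
\end{equation}
and
\begin{equation}\label{gain}
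\Psi(g_\theta\Lambda)\le K_j^{-(1-\frac1j)+\eta}\,\Psi(\Lambda).
\end{equation}
\end{proposition}

\begin{proof}
Let $H_1\subset\dots\subset H_d=\R^d$ be the subspaces attached to the successive minima of $\Lambda$. The \emph{type} of a point of $\Omega$ with direction $v$ is the least $j$ for which $\dist(v,H_j)\le1/K_j$. Let $X^j$ be the set of points of $\Lambda\cap\Omega$ of type $j$.

By subadditivity, $M(\Lambda)\le d^pW(X^j)^p$ for some $j$. Write $K=K_j$. Proposition \ref{step}, with $H=H_j$ and $\epsilon=\eta/2$, provides a $K$-cube $\theta$ with
$$M(\Lambda)\le C_\eta K^{J(j-1)+\eta/2}\,W(X^j\cap\Omega_\theta)^p.$$
Since $K\ge K_1$ is large, \eqref{cost} follows from \eqref{resc}.

The set $X^j\cap\Omega_\theta$ is nonempty, because $M(\Lambda)>0$. Let $v$ be the direction of one of its points. The definition of type gives
$$\dist(v,H_i)\le K^{-1}\ \text{ for }i\ge j,\qquad K_{j-1}^{-1}<\dist(v,H_i)\lesssim1\ \text{ for }1\le i<j.$$
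Let $\Delta_i$ be the factor by which $g_\theta$ multiplies volumes in $H_i$, with $\Delta_0=1$. By Lemma \ref{vol},
$$\Delta_i\sim K^{i-1}\ \text{ for }i\ge j,\qquad K^i/K_{j-1}\lesssim\Delta_i\lesssim K^i\ \text{ for }0\le i<j.$$

Consider the flag $(g_\theta(\Lambda\cap H_i))_i$ in $g_\theta\Lambda$. By \eqref{mink}, its lengths are $l_i\sim\lambda_i\Delta_i/\Delta_{i-1}$. Hence
$$l_j\gtrsim\lambda_j,\qquad l_i\gtrsim K\lambda_i/K_{j-1}\ \text{ for }i\ne j.$$
Since $K$ is large in terms of $K_{j-1}$, we obtain
$$l_j\ge K^{-\eta/2}\lambda_j,\qquad l_i\ge K^{-\eta/2}K\lambda_i\ \text{ for }i\ne j.$$
Lemmas \ref{flag} and \ref{soft} now give \eqref{gain}.
\end{proof}

\section{The proof of Theorem \ref{main}}

Proposition \ref{key} leads us to compare $J(j-1)$ with $1-1/j$. Write $E=E(p)$.

\begin{lemma}\label{num}
We have $J(j-1)\le(1-\frac1j)E$ for $1\le j\le d$.
\end{lemma}

\begin{proof}
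The case $j=1$ is trivial, so let $j\ge2$. Put $\varepsilon_i=p-kr_i/i$, so that $i\varepsilon_i\le E$ for $2\le i\le d$. Taking $m=i-1$ in the definition of $J$, we see that $J(j-1)$ is the largest of $(j-1)p/2$ and the numbers
$$T_i=(i-1)\varepsilon_i+j-i,\qquad 2\le i\le j.$$
Since $jp/2\le E$, the first quantity is acceptable. For $T_i$ there are three cases.

If $\varepsilon_i\ge j$, then
$$T_i\le(i-1)\varepsilon_i+\frac{j-i}j\varepsilon_i=\Big(1-\frac1j\Big)i\varepsilon_i\le\Big(1-\frac1j\Big)E.$$

If $\varepsilon_i<j$ and $p\ge2i$, then $T_i\le i(j-1)\le(j-1)p/2$.

Finally let $p<2i$. As $k\ge2$, we have $kr_i/i\ge i+1$. Hence $\varepsilon_i\le p-i\le p/2$, and $T_i\le(j-1)p/2$ because $p\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix $\eta$ and the parameters of Section \ref{sec:main}. We may assume $N\ge2$. Split the nonzero points of $\Z^d\cap[-N,N]^d$ according to their signs, the position of a largest coordinate, and its size. This gives $O_\eta(\log N)$ sets. After a signed permutation of the coordinates, each is contained in $Y\Omega$ for some $1\le Y\le N$. By \eqref{inv}, it suffices to estimate $M(\Lambda)$ for $\Lambda=Y^{-1}\Z^d$. We may assume that $M(\Lambda)>0$.

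By Proposition \ref{key} and Lemma \ref{num}, each lattice $\Lambda'$ with $M(\Lambda')>0$ admits $j$ and a $K_j$-cube $\theta$ for which
$$\frac{M(\Lambda')}{\Psi(\Lambda')^E}\le K_j^{(1+E)\eta}\,\frac{M(g_\theta\Lambda')}{\Psi(g_\theta\Lambda')^E}.$$
Starting from $\Lambda$, iterate this until the product $Q$ of the numbers $K_j$ used first exceeds $4N^2$. Then $Q\le4K_dN^2$, and we obtain a cube $\Theta$ of side $1/Q$ with
\begin{equation}\label{iter}
\frac{M(\Lambda)}{\Psi(\Lambda)^E}\le Q^{(1+E)\eta}\,\frac{M(\Lambda^*)}{\Psi(\Lambda^*)^E},\qquad\Lambda^*=g_\Theta\Lambda.
\end{equation}

The slopes of the points of $\Lambda\cap\Omega$ have rational coordinates with denominators at most $2N$. Two distinct slopes thus differ by at least $(2N)^{-2}$ in some coordinate, and $\Theta$ contains at most one of them. It follows that $\Lambda^*\cap\Omega$ lies on a single line through the origin. This set is nonempty, bounded and does not contain $0$, so
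$$1\le|\Lambda^*\cap\Omega|\lesssim\lambda_1(\Lambda^*)^{-1}\le\Psi(\Lambda^*).$$
Here we use the hypothesis $d\ge2$: it gives $E\ge p$, so that the trivial estimate on a line is enough. Namely,
$$M(\Lambda^*)\le|\Lambda^*\cap\Omega|^p\le|\Lambda^*\cap\Omega|^E\lesssim\Psi(\Lambda^*)^E.$$
Since $\Psi(\Lambda)=d^{1/b}Y$, inequality \eqref{iter} yields
$$M(\Lambda)\lesssim_\eta N^{E+2(1+E)\eta}.$$
As $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Now $d=2$ and $p=k(k+1)$, so that $J(1)=p/2$ and $E=p$. Given $\eta>0$, fix $K$ so large that Proposition \ref{step}, with $H=\R^2$ and $\kappa=c_1K^{-k}$, holds with the factor $K^{p/2+\eta}$ and no further constant.

After changing signs and splitting into $O_\eta(\log 2Y)$ pieces, we must estimate $W(X)$, where $X$ consists of the integer points with
$$Y'\le x_1\le(1+\kappa)Y',\qquad0\le x_2\le Z,$$
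and $1\le Y'\le Y$. Let $Q=K^m$ be the least power of $K$ that is at least $Z/Y'$. The map $x\mapsto(x_2/(QY'),x_1/Y')$ sends $X$ into $\Omega$. Apply Proposition \ref{step} and rescale, $m$ times in succession. We get
$$W(X)^p\le Q^{p/2+\eta}\,W(\{x\in X:\ h\le x_2/x_1\le h+1\})^p$$
for some integer $h$. The map $x\mapsto(x_1,x_2-hx_1)$ sends the last set into $\Z^2\cap[0,2Y']^2$. By \eqref{inv} and part (1),
$$W(X)^p\lesssim_\eta(Z/Y')^{p/2+\eta}(Y')^{p+\eta}\le Z^\eta(YZ)^{p/2},$$
which gives the result.
\end{proof}

\end{document}
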